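\documentclass[conference,a4paper]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\exn}{\ex(n,\{C_3,C_4\})}

\begin{document}

\title{Twisted Incidence Graphs and the Conjecture of Allen, Keevash, Sudakov and Verstra\"ete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a construction of graphs without triangles and four-cycles, based on a coset argument like the one behind twisted Reed--Solomon codes.
One explicit subfamily exists over every prime field $\Fq$ with $q \equiv 1 \pmod{35}$ and is denser, by a constant factor, than any bipartite graph without four-cycles.
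We deduce that $\exn \geq 1.00078\,(n/2)^{3/2}$ for \emph{all} sufficiently large $n$, which proves a conjecture of Allen, Keevash, Sudakov and Verstra\"ete.
\end{abstract}

\section{Introduction}

\noindent
A graph has \emph{girth at least five} if it contains neither a triangle $C_3$ nor a four-cycle $C_4$.
Let $\exn$ be the largest number of edges of such a graph on $n$ vertices, and let $z(n,C_4)$ be the same maximum taken over bipartite graphs.
The standard examples are incidence graphs of projective planes, for which $z(n,C_4) \sim (n/2)^{3/2}$, and the classical upper bound is $\exn \leq (\frac12+o(1))\,n^{3/2}$ \cite{KST,Reiman}.
Erd\H{o}s \cite{Erdos} conjectured that the bipartite examples are asymptotically optimal; see also \cite{ES}.

Allen, Keevash, Sudakov and Verstra\"ete \cite{AKSV} showed that the analogous statement fails if $C_4=K_{2,2}$ is replaced by $K_{2,t}$ for an odd $t \geq 3$.
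This led them to conjecture \cite[Conjecture~1.7]{AKSV} that
\begin{align}
\liminf_{n \to \infty} \frac{\exn}{z(n,C_4)} > 1. \label{eq:conj}
\end{align}
This asks for more than a counterexample to the conjecture of Erd\H{o}s, since the gain has to be present at every large order $n$.
In particular, it does not suffice to give graphs whose orders form a geometric progression, as happens over fields of one fixed characteristic.

In this paper, we prove \eqref{eq:conj}.
Our tool is a coset argument like the one behind the twisted Reed--Solomon codes of Beelen, Puchinger and Rosenkilde \cite{BPR}, which were in turn inspired by Sheekey \cite{Sheekey}.
Their observation is that a polynomial
\[
a_0 + a_1x + \ldots + a_{k-1}x^{k-1} + \theta a_0 x^k, \qquad \theta a_0 \neq 0,
\]
has a prescribed product of roots.
It therefore cannot have $k$ roots in a multiplicative subgroup that avoids this product.
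For $k=2$, this prevents a line from meeting a hyperbola in two points of chosen cosets, and a double intersection of this kind is what creates a four-cycle in our setting.

We start from the points and lines of an affine plane and add edges between points, so that the new neighbours of each point lie on a line or on a hyperbola.
By the coset argument, only lines whose slope lies in one subgroup can close a short cycle.
We delete some of these lines and remove a few points from the others.
A suitable choice modulo $5$ gains more than it loses.
Since only multiplicative subgroups are involved, the construction is available over prime fields, and this gives all large $n$.

Earlier improvements on the bipartite bound concern lower-order terms.
Parsons \cite{Parsons} gained $\Omega(n)$ edges for special $n$, and Ma and Yang \cite{MaYang} proved $\exn \geq z(n,C_4)+\Omega(n^{5/4})$.
The latter is the closest work to ours.
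It also trades lines for edges between points, as do amalgamation constructions of small regular graphs \cite{Jorgensen}.
Ma and Yang alter $O(\sqrt n)$ lines, while we alter a positive proportion of all lines.
Lv, Lu and Fang \cite{LLF} constructed tripartite graphs of girth at least five with about $0.3503\,n^{3/2}$ edges, just below $2^{-3/2}=0.35355\ldots$
Computer searches for small $n$ are reported in \cite{GJJV}.

\section{Preliminaries}

\noindent
This section fixes notation and collects the three facts that we need.
Throughout, $\Fq$ is the field of order $q$ and $\ZZ_d$ is the additive group of integers modulo $d$.
For $u \in \Fq^*$ and $b \in \Fq$ we write
\[
\ell_{u,b} = \{ (x,\, x/u+b) : x \in \Fq^* \}.
\]
We call the elements of $\Fq^* \times \Fq$ \emph{points} and the sets $\ell_{u,b}$ \emph{lines}.
Two distinct points lie on at most one line, and they lie on exactly one if they differ in both coordinates.

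The first fact is the case $k=2$ of the argument in \cite[Section~IV-A]{BPR}.

\begin{lemma}[\!\!\cite{BPR}]\label{lem:twist}
Let $\theta,a_0 \in \Fq^*$ and $a_1 \in \Fq$.
If $a_0+a_1x+\theta a_0x^2$ has two distinct roots $\alpha_1,\alpha_2 \in \Fq$, then $\theta\alpha_1\alpha_2=1$.
\end{lemma}
\begin{IEEEproof}
The polynomial equals $\theta a_0(x-\alpha_1)(x-\alpha_2)$.
Compare the constant terms.
\end{IEEEproof}

The second fact is the upper bound for bipartite graphs.

\begin{lemma}[\!\!{\cite[Proposition~1.4]{KSV}; see also \cite{MaYang}}]\label{lem:bip}
For $n \geq 2$,
\[
z(n,C_4) \leq \tfrac{n}{4}\left(1+\sqrt{2n-3}\right).
\]
In particular, $z(n,C_4) \leq (1+o(1))(n/2)^{3/2}$.
\end{lemma}

The third follows from the prime number theorem for arithmetic progressions.

\begin{lemma}[\!\!\cite{Davenport}]\label{lem:primes}
For each fixed $M \geq 1$, there are infinitely many primes congruent to $1$ modulo $M$, and the ratio of consecutive such primes tends to $1$.
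\end{lemma}

\section{Twisted Incidence Graphs}

\noindent
We now describe the construction.
Fix integers $d \geq 2$ and $m,r \geq 1$ such that $q = dmr+1$ is a prime power, and let $\omega$ be a primitive element of $\Fq$.
Let $G=\langle \omega^m \rangle$ be the subgroup of index $m$ in $\Fq^*$.
Its cosets are $\eta_jG$, where $\eta_j=\omega^j$ and $0 \leq j<m$.
Since $|G|=dr$, the map
\[
\tau : G \to \ZZ_d, \qquad \omega^{mi} \mapsto i \bmod d,
\]
is a surjective homomorphism.

\begin{definition}
An element $x \in \eta_jG$ has \emph{class} $j$ and \emph{type} $\tau(x/\eta_j)$.
The class and type of a point $(x,y)$ are those of $x$.
A line $\ell_{u,b}$ is \emph{special of type} $\tau(u)$ if $u \in G$, and \emph{ordinary} otherwise.
\end{definition}

Each combination of a class and a type is shared by exactly $r$ elements of $\Fq^*$.
The remaining choices in the construction do not depend on $q$, and we collect them in one object.

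\begin{definition}
A \emph{pattern} $\Pi$ modulo $d$ consists of a partition of $\ZZ_d$ into non-empty sets $X$ and $Y$, together with a subset $W_z \subseteq \ZZ_d$ for each $z \in \ZZ_d$.
We call $W_z$ the \emph{window} of $z$, and we put
\begin{align*}
e &= |\{z \in \ZZ_d : W_z=\emptyset\}|, &
w &= |X||Y|+\sum_{z \in \ZZ_d}|W_z|.
\end{align*}
A point is a \emph{source} if its type is in $X$, and a \emph{target} if its type is in $Y$.
\end{definition}

\begin{definition}\label{def:graph}
The vertices of the \emph{twisted incidence graph} $\Gamma_q(\Pi,m)$ are all points, all ordinary lines, and all special lines whose type has a non-empty window.
Its edges are as follows.
\begin{enumerate}[label=(\alph*)]
\item An ordinary line is joined to all of its points.
\item A special line of type $z$ is joined to those of its points whose type is in $W_z$.
\item A source $(x,y)$ and a target $(x',y')$ are joined if they have the same class $j$ and
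\begin{align}
y'-y = \frac{\eta_j}{x}\,(x'-x). \label{eq:twist}
\end{align}
\end{enumerate}
The edges in (c) are \emph{twist edges}, and their two ends are \emph{twist neighbours}.
\end{definition}

\begin{remark}
Both kinds of adjacency can be expressed through Ruzsa's Sidon set $S=\{(s,s) : s \in \Fq^*\}$ in $\Fq^* \times \Fq$ \cite{Ruzsa}.
Indeed, $(x,y) \in \ell_{u,b}$ says that $(x/u,\,y-b) \in S$, and \eqref{eq:twist} says that $(\eta_jx'/x,\,y'-y+\eta_j) \in S$.
\end{remark}

The size of the graph is easily determined.

\begin{lemma}\label{lem:count}
The graph $\Gamma_q(\Pi,m)$ has $N$ vertices and $E$ edges, where
\begin{align*}
N &= q(q-1)\left(2-\frac{e}{dm}\right), \\
E &= q(q-1)^2\left(1-\frac{d^2-w}{d^2m}\right).
\end{align*}
\end{lemma}
\begin{IEEEproof}
There are $q(q-1)$ points and $q(q-1)$ lines.
Each type is shared by $qr$ special lines, so $eqr$ lines are left out.
As $r=(q-1)/(dm)$, this gives $N$.

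There are $q(q-1)(1-\frac1m)$ ordinary lines, each of degree $q-1$.
A special line of type $z$ is joined to $mr|W_z|$ points.
To specify a twist edge, we choose the class $j$ and then $x$, $x'$ and $y$, in $m \cdot r|X| \cdot r|Y| \cdot q$ ways; then \eqref{eq:twist} determines $y'$.
Altogether,
\[
E = q(q-1)^2\left(1-\tfrac1m\right) + qmr^2w,
\]
and $mr^2=(q-1)^2/(d^2m)$.
\end{IEEEproof}

To compare this with the bipartite bound, we define
\begin{align}
\rho(\Pi,m) = \left(1-\frac{d^2-w}{d^2m}\right)\left(1-\frac{e}{2dm}\right)^{-3/2}. \label{eq:rho}
\end{align}
Lemma~\ref{lem:count} then yields
\begin{align}
E = \rho(\Pi,m)\,\sqrt{1-1/q}\;(N/2)^{3/2}. \label{eq:EN}
\end{align}

\section{Twisted Incidence Graphs of Girth at Least Five}

\noindent
Most patterns produce four-cycles.
We first characterise those that do not, and then exhibit one of them with $\rho>1$.

\subsection{A Criterion}

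\noindent
The next lemma locates the lines that can close a short cycle.
Its second part is where Lemma~\ref{lem:twist} enters.

\begin{lemma}\label{lem:nbhd}
The following hold for every pattern.
\begin{enumerate}[label=(\alph*)]
\item A source $P$ of type $s$ and all its twist neighbours lie on one special line $\ell(P)$, which has type $s$.
Distinct sources of the same class have distinct lines $\ell(P)$.
\item Let $Q$ be a target of type $t$, and let $P_1,P_2$ be distinct twist neighbours of $Q$, of types $s_1,s_2$.
Then $P_1$ and $P_2$ lie on a line, and this line is special of type $s_1+s_2-t$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(a) Let $P=(x,y)$ have class $j$, and put $u=x/\eta_j$ and $b=y-\eta_j$.
Equation \eqref{eq:twist} is equivalent to $y'=x'/u+b$, and it also holds for $(x',y')=(x,y)$.
So we take $\ell(P)=\ell_{u,b}$.
Here $u \in G$ and $\tau(u)=s$.
For fixed $j$, the pair $(u,b)$ determines $P$.

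(b) Let $Q=(x',y')$ have class $j$, and write $P_i=(x_i,y_i)$.
By \eqref{eq:twist}, both $P_i$ lie on the hyperbola
\begin{align}
y = y'+\eta_j-\frac{\eta_jx'}{x}. \label{eq:hyp}
\end{align}
Each coordinate of a point on \eqref{eq:hyp} determines the other.
Hence $P_1$ and $P_2$ differ in both coordinates and lie on some line $\ell_{u,b}$.
Substitute $y=x/u+b$ in \eqref{eq:hyp} and multiply by $x$.
We see that $x_1$ and $x_2$ are roots of
\[
\eta_jx' + (b-y'-\eta_j)\,x + \frac{1}{u}\,x^2 .
\]
This is the polynomial of Lemma~\ref{lem:twist} with $a_0=\eta_jx'$ and $\theta=(\eta_jx'u)^{-1}$.
Therefore
\[
u = \frac{x_1x_2}{\eta_jx'} = \frac{(x_1/\eta_j)(x_2/\eta_j)}{x'/\eta_j}.
\]
The three elements in the last fraction belong to $G$.
So $u \in G$ and $\tau(u)=s_1+s_2-t$.
\end{IEEEproof}

The class $j$ does not appear in the conclusions of Lemma~\ref{lem:nbhd}.
This is the purpose of the factor $\eta_j$ in \eqref{eq:twist}: all $m$ classes receive twist edges, but they all endanger the same fraction $1/m$ of the lines.

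\begin{definition}\label{def:adm}
A pattern is \emph{admissible} if
\begin{enumerate}[label=(\roman*)]
\item $W_z \cap Y=\emptyset$ for all $z \in X$, and
\item $s_1+s_2-z \in X$ for all $z \in \ZZ_d$ and all $s_1,s_2 \in W_z \cap X$, where $s_1=s_2$ is allowed.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:girth}
If $\Pi$ is admissible, then $\Gamma_q(\Pi,m)$ has girth at least five.
For $r \geq 2$, the converse also holds.
\end{theorem}
\begin{IEEEproof}
Let $\Pi$ be admissible, and suppose that $C$ is a cycle of length three or four.
No two lines are adjacent, so $C$ contains at most two lines.

If $C$ contains two lines, then it has length four and the two lines share two points.
This is impossible.

If $C$ contains no line, then it consists of twist edges.
It therefore alternates between two sources $P,P'$ and two targets, all of the same class.
By Lemma~\ref{lem:nbhd}(a), both targets lie on the distinct lines $\ell(P)$ and $\ell(P')$.
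This is again impossible.

So $C$ contains exactly one line $L$, and the rest of $C$ is a path of one or two twist edges.
There are three cases.
\begin{itemize}
\item The path is a single edge, from a source $P$ to a target.
Both ends lie on $L$ and on $\ell(P)$, so $L=\ell(P)$.
Thus $L$ is special, has type in $X$, and is joined to a target.
This contradicts (i).
\item The path has two edges, and its middle vertex is a source $P$.
Its ends are two targets on both $L$ and $\ell(P)$.
Again $L=\ell(P)$, contradicting (i).
\item The path has two edges, and its middle vertex is a target, of type $t \in Y$.
Its ends are sources, of types $s_1,s_2 \in X$.
By Lemma~\ref{lem:nbhd}(b), $L$ is special of type $z=s_1+s_2-t$.
As $L$ is joined to both sources, $s_1,s_2 \in W_z \cap X$.
Now (ii) gives $t=s_1+s_2-z \in X$, a contradiction.
\end{itemize}

For the converse, let $r \geq 2$.
Suppose that $z \in X$ and $t \in W_z \cap Y$.
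A source $P$ of type $z$ has $r$ twist neighbours of type $t$.
All of them are joined to $\ell(P)$, which gives a four-cycle.
Suppose instead that $s_1,s_2 \in W_z \cap X$ and $t=s_1+s_2-z \in Y$.
A target of type $t$ has $r$ twist neighbours of each type in $X$, so it has two distinct ones of types $s_1$ and $s_2$.
The line through these has type $z$ and is joined to both, which again gives a four-cycle.
\end{IEEEproof}

\subsection{A Pattern Modulo Five}

\noindent
For a fixed pattern and $m \to \infty$, expanding \eqref{eq:rho} gives
\begin{align}
\rho(\Pi,m) = 1+\frac{3de-4(d^2-w)}{4d^2m}+O(m^{-2}). \label{eq:expand}
\end{align}
We therefore look for an admissible pattern with $3de>4(d^2-w)$.

\begin{definition}\label{def:five}
The pattern $\Pi_5$ modulo $5$ has $X=\{0,1\}$, $Y=\{2,3,4\}$, and
\begin{gather*}
W_0=W_1=W_3=\emptyset, \\
W_2=\{1,2,3,4\}, \qquad W_4=\{0,2,3,4\}.
\end{gather*}
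\end{definition}

\begin{theorem}\label{thm:five}
The pattern $\Pi_5$ is admissible, and
\[
\rho(\Pi_5,m) = \left(1-\frac{11}{25m}\right)\left(1-\frac{3}{10m}\right)^{-3/2}.
\]
\end{theorem}
\begin{IEEEproof}
Condition (i) holds because $W_0$ and $W_1$ are empty.
Condition (ii) has content only for $z=2$ and $z=4$.
For $z=2$ we have $W_2 \cap X=\{1\}$ and $1+1-2=0 \in X$.
For $z=4$ we have $W_4 \cap X=\{0\}$ and $0+0-4=1 \in X$ in $\ZZ_5$.
Finally, $e=3$ and $w=6+4+4=14$, and the formula follows from \eqref{eq:rho}.
\end{IEEEproof}

For this pattern, $3de=45$ and $4(d^2-w)=44$, so the coefficient of $1/m$ in \eqref{eq:expand} is positive.
We will use $m=7$.

\begin{corollary}\label{cor:35}
For every prime power $q \equiv 1 \pmod{35}$, there is a graph of girth at least five with
\[
\tfrac{67}{35}\,q(q-1) \text{ vertices and } \tfrac{164}{175}\,q(q-1)^2 \text{ edges.}
\]
Moreover, $\rho_0 := \rho(\Pi_5,7)$ satisfies $\rho_0>1.00078$.
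\end{corollary}
\begin{IEEEproof}
Apply Theorems~\ref{thm:girth} and~\ref{thm:five} and Lemma~\ref{lem:count} to $\Gamma_q(\Pi_5,7)$.
For the last claim,
\[
\rho_0^2=\left(\frac{164}{175}\right)^2\left(\frac{70}{67}\right)^3=\frac{1506176}{1503815}>1.00157,
\]
whereas $1.00078^2<1.001561$.
\end{IEEEproof}

\subsection{The Role of the Windows}

\noindent
It would be simpler to keep or delete each special line as a whole.
The following shows that nothing can be gained in that way.

\begin{theorem}
Let $\Pi$ be an admissible pattern in which each window is either empty or all of $\ZZ_d$.
Then $\rho(\Pi,m)<1$ for every $m \geq 1$.
\end{theorem}
\begin{IEEEproof}
Suppose that $W_z=\ZZ_d$ for some $z$, and fix $s \in X$.
Condition (ii) gives $s+X \subseteq z+X$.
These two sets have the same size, so they are equal.
Then $z+s \in s+X$, that is, $z \in X$.
This contradicts (i), because $Y \neq \emptyset$.

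Hence all windows are empty, so $e=d$ and $w=|X||Y| \leq d^2/4$.
By \eqref{eq:rho} and the strict form of Bernoulli's inequality,
\[
\rho(\Pi,m) \leq \left(1-\frac{3}{4m}\right)\left(1-\frac{1}{2m}\right)^{-3/2}<1. \IEEEQEDhereeqn
\]
\end{IEEEproof}

\section{Non-Bipartite Extremal Graphs}

\noindent
We now pass from the orders in Corollary~\ref{cor:35} to all large $n$ and obtain our main result.

\begin{theorem}\label{thm:main}
As $n \to \infty$,
\[
\exn \geq (\rho_0-o(1))\,(n/2)^{3/2}.
\]
Consequently,
\[
\liminf_{n \to \infty}\frac{\exn}{z(n,C_4)} \geq \frac{164}{175}\left(\frac{70}{67}\right)^{3/2}>1.00078,
\]
and the conjecture \eqref{eq:conj} is true.
\end{theorem}
\begin{IEEEproof}
For large $n$, let $q$ be the largest prime with $q \equiv 1 \pmod{35}$ and
\[
N := \tfrac{67}{35}\,q(q-1) \leq n .
\]
By Lemma~\ref{lem:primes}, $q \to \infty$ and $N=(1-o(1))\,n$.
Add $n-N$ isolated vertices to $\Gamma_q(\Pi_5,7)$.
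The resulting graph has $n$ vertices and girth at least five.
By \eqref{eq:EN}, it has
\[
\rho_0\sqrt{1-1/q}\;(N/2)^{3/2}=(\rho_0-o(1))\,(n/2)^{3/2}
\]
edges.
The second statement now follows from Lemma~\ref{lem:bip} and Corollary~\ref{cor:35}.
\end{IEEEproof}

In particular, the asymptotic formula proposed by Erd\H{o}s fails along every sequence of orders tending to infinity.
The theorem also gives structural information.

\begin{corollary}\label{cor:far}
For all sufficiently large $n$, every $n$-vertex graph of girth at least five with $\exn$ edges must lose at least $n^{3/2}/4000$ edges in order to become bipartite.
\end{corollary}
\begin{IEEEproof}
A bipartite subgraph has at most $z(n,C_4)$ edges.
By Theorem~\ref{thm:main} and Lemma~\ref{lem:bip}, at least $(\rho_0-1-o(1))\,2^{-3/2}n^{3/2}$ edges must be deleted.
Finally, $0.00078 \cdot 2^{-3/2}>1/4000$.
\end{IEEEproof}

\begin{remark}
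For every odd $k \geq 5$, the extremal $\{C_4,C_k\}$-free graphs can be made bipartite by deleting $o(n^{3/2})$ edges \cite{AKSV}.
Corollary~\ref{cor:far} shows that this breaks down for $k=3$.
Three colours already suffice for the gain: lines, sources and targets form a proper colouring of any twisted incidence graph.
\end{remark}

\section{Numerical Examples}

\noindent
Table~\ref{tab:rho} lists some values of the formula in Theorem~\ref{thm:five}, and explains the choice $m=7$.

\begin{table}[h]
\caption{The ratio $\rho(\Pi_5,m)$, rounded to six decimals.}
\label{tab:rho}
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c||c|c}
$m$ & $\rho(\Pi_5,m)$ & $m$ & $\rho(\Pi_5,m)$ \\
\hline
$3$ & $0.999436$ & $6$ & $1.000779$ \\
$4$ & $1.000409$ & $7$ & $1.000785$ \\
$5$ & $1.000698$ & $8$ & $1.000762$
\end{tabular}
\end{table}

As a concrete instance, take the prime $q=1471=35 \cdot 42+1$.
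The graph $\Gamma_q(\Pi_5,7)$ has $4\,139\,394$ vertices and $2\,978\,880\,912$ edges.
By Lemma~\ref{lem:bip}, a bipartite $C_4$-free graph of the same order has fewer than $2\,978\,600\,000$ edges.

\section{Conclusion}

\noindent
A product-of-roots condition like that of twisted Reed--Solomon codes reduces the girth of a twisted incidence graph to a finite condition on a pattern in $\ZZ_d$.
One pattern modulo $5$ yields
\[
0.35383\,n^{3/2} \leq \exn \leq \left(\tfrac12+o(1)\right)n^{3/2}
\]
for all large $n$, and this proves the conjecture of Allen, Keevash, Sudakov and Verstra\"ete.
We do not claim that the pattern is optimal, and the true constant remains undetermined.
Our graphs are not regular, so they also leave open whether there are $k$-regular graphs of girth five on $(2-c)k^2$ vertices for some $c>0$ and all large $k$.

\end{document}
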